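\documentclass{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sgn}{\operatorname{sgn}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\begin{document}

\title[Ground states of the planar spin glass]{Ground states of the planar Edwards--Anderson spin glass: uniqueness for Gaussian couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Edwards--Anderson model on $\Z^2$ with Gaussian couplings almost surely has exactly one pair of ground states. No restriction is placed on the boundary conditions that produce them.
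\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Ground states}
Attach independent standard Gaussian couplings $J_{xy}$ to the edges of $\Z^2$. A configuration $\sigma\in\{\pm1\}^{\Z^2}$ is a \emph{ground state} of the Edwards--Anderson model \cite{EA} if
\[
\sum_{x\in A,\ y\notin A,\ x\sim y}J_{xy}\sigma_x\sigma_y\ge0\qquad\text{for every finite }A\subset\Z^2 .
\]
Ground states exist by compactness, and they come in pairs $\pm\sigma$.

\begin{thm}\label{thm-main}
Almost surely there is exactly one pair of ground states.
\end{thm}

This is the two-dimensional uniqueness conjecture discussed in \cite{NS,ADNS,AD}. Newman and Stein \cite{NS} showed that two ground states sampled from a translation-covariant metastate differ by at most one domain wall. In the half-plane, uniqueness for metastates was proved by Arguin, Damron, Newman and Stein \cite{ADNS}, and Arguin and Damron \cite{AD} showed that the total number of ground states is two or infinite. For recent work on critical droplets and on necessary conditions for multiplicity, see Newman and Stein \cite{NS26} and the references there.

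\begin{rmk}
A metastate describes limits under boundary conditions chosen independently of $J$. Theorem \ref{thm-main} also covers boundary conditions that depend on $J$, and it excludes domain walls of density zero. By compactness, finite-volume ground states converge, up to sign, uniformly over all boundary conditions. We make no claim about positive temperature.
\end{rmk}

\subsection{Joins}
We use the classical translation into a matching problem \cite{BMRU}. From now on, vertices and edges belong to the dual lattice, which we identify with $\Z^2$. For an edge set $X$, let $\partial X$ be its set of vertices of odd degree. We call $X$ a \emph{$T$-join} if $\partial X=T$. For a vertex set $B$, let $\delta B$ be the \emph{cut} formed by the edges leaving $B$. For a function $f$ on edges, put $f(X)=\sum_{e\in X}f_e$.

Let $w_e=|J_e|$ and $T=\partial\{e:J_e<0\}$. The weights $w_e$ are independent of $T$. Almost surely they are \emph{generic}, that is, linearly independent over $\mathbb Q$. Passing to the set of unsatisfied edges identifies pairs $\pm\sigma$ with $T$-joins $\alpha$. Set
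\[
K^\alpha_e=w_e\quad(e\notin\alpha),\qquad K^\alpha_e=-w_e\quad(e\in\alpha).
\]
Then $\alpha$ is a ground state if and only if $K^\alpha(Z)\ge0$ for all finite cycles $Z$. By genericity, the symmetric difference of two ground states contains no finite cycle.

Write $\Lambda(r)=[-r,r]^2$. The quantitative part of the proof is the following result.

\begin{thm}\label{thm-quant}
With probability tending to one as $L\to\infty$, the following hold.
\begin{enumerate}
\item[(i)] The indicator vectors of all ground states, restricted to $\Lambda(L)$, span a real vector space of dimension at most $CL^{1.32}$.
\item[(ii)] For any ground states $\alpha,\alpha'$ there is $W\subset\alpha\sd\alpha'$, contained in $\Lambda(200L)$ and equal to $\alpha\sd\alpha'$ in $\Lambda(L)$, such that
\[
|\partial W|+|K^\alpha(W)|\le L^{0.67}.
\]
\end{enumerate}
\end{thm}

All that matters about the exponents is that their sum is less than $2$.

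\subsection{Potentials}\label{sec-pot}
Consider a finite connected graph with generic positive weights, a vertex set $T$ of even size and a root $o$. Let $M_x$ be the minimum $(T\sd\{o\}\sd\{x\})$-join, and put $M=M_o$ and $\pi(x)=w(M_x)$. Regard an edge $e=xy$ as an interval of length $w_e$. At distance $a$ from $x$, extend $\pi$ by $\min\{\pi(x)+a,\ \pi(y)+w_e-a\}$. Thus $\pi$ has slopes $\pm1$. Its \emph{critical values} are the numbers $\pi(x)$ and the edge maxima $(\pi(x)+\pi(y)+w_e)/2$.

\begin{prop}[Seb\H{o} \cite{Sebo}]\label{prop-sebo}
Let $\lambda$ be a non-critical value and let $x$ be a vertex. A component of $\{\pi<\lambda\}$ has no boundary point on the edges of $M_x$ if it contains $x$. Otherwise it has exactly one.
\end{prop}

Seb\H{o} states this for distances in bipartite graphs with conservative weights $\pm1$. To obtain the form above, apply his theorem to $K^{M_x}$, after approximating a large multiple of $w$ by even integers and subdividing the edges.

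For a vertex set $B$ with $o\notin B$, let $y_B$ be the Lebesgue measure of the levels $\lambda$ at which $B$ is the vertex set of a component of $\{\pi<\lambda\}$. We only consider sets with $y_B>0$. They are connected and \emph{laminar}: any two are nested or disjoint. Counting the points of each level on an edge gives
\begin{equation}\label{eq-dual}
w_e=s_e+\sum_{B:\,e\in\delta B}y_B,\qquad s\ge0,\qquad s|_M=0,\qquad |M\cap\delta B|=1 .
\end{equation}
This is an optimal dual solution in the sense of Edmonds and Johnson \cite{EJ}. Consequently, for every edge set $N$,
\begin{equation}\label{eq-excess}
K^M(N)=s(M\sd N)+\sum_By_B\bigl(|(M\sd N)\cap\delta B|-1\bigr).
\end{equation}
A term of the last sum can be negative only if $|B\cap\partial N|$ is odd.

We record two further properties. First, if $x,x'$ lie in a connected subgraph $H$, then
\begin{equation}\label{eq-sep}
\sum_{B\text{ separating }x\text{ and }x'}y_B\le2\osc_H\pi .
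\end{equation}
Second, let $\widehat B$ be the union of $B$ and those components of its complement that do not contain $o$. Then $\delta\widehat B\subset\delta B$, and the edge of $M\cap\delta B$ belongs to $\delta\widehat B$. Indeed, for $x\in B$ the set $M\sd M_x$ crosses $\delta\widehat B$, whereas $M_x$ does not.

The next estimate is proved in Appendix \ref{app-osc}.

\begin{prop}\label{prop-osc}
For Gaussian couplings on a square torus, of any size and with any root, and for every box $Q$ of side $n$ in it,
\[
\E\exp(c\osc_Q\pi)\le(n+2)^C .
\]
\end{prop}

In Section \ref{sec-cheap} we show that there cannot be many disjoint long paths of small energy. In Section \ref{sec-quant} we deduce Theorem \ref{thm-quant}, by bounding the effective rank of a Pfaffian kernel. In Section \ref{sec-main} we show that all ground states satisfy complementary slackness for one stationary dual solution. A rigidity argument then excludes domain walls.

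\section{Systems of paths of small energy}\label{sec-cheap}

Fix
\[
\beta=10^{-4},\qquad\varepsilon=10^{-6},\qquad m=20/\beta,\qquad\ell=\log^2L,
\]
and let $L$ be large. The notation $\lesssim$ hides constants independent of $L$. In this section and the next, $M,\pi,y,s$ refer to the torus of side $400mL$, with couplings copied from a fundamental domain centred at the origin. We write $K=K^M$.

By Proposition \ref{prop-osc}, the event $\Omega_0=\{\osc\pi\le\ell/2\}$ has probability at least $1-L^{-10}$. On $\Omega_0$ we have $w_e\le\ell$, and \eqref{eq-excess} and \eqref{eq-sep} give
\begin{equation}\label{eq-lower}
K(N)\ge-\tfrac12\ell|\partial N|\qquad\text{for every edge set }N.
\end{equation}
Define the \emph{cost} of $N$ by $\|N\|=K(N)+\ell|\partial N|$. On $\Omega_0$ it is at least $\ell|\partial N|/2$.

A \emph{system} consists of one or two edge sets, and its cost is the sum of their costs. It \emph{carries} $n$ paths if the union of its sets contains $n$ edge-disjoint self-avoiding paths. Diameters are measured in the maximum norm. A path \emph{crosses} a rectangle if it joins the two short sides inside it. A \emph{copy} of a rectangle is its image under a lattice translation, possibly composed with a rotation by a right angle.

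\subsection{From one location to all locations}

\begin{lem}\label{lem-spread}
There is $\eta>0$ with the following property. Let $L^{1/2}\le D\le L$ and $I=(L/D)^2L^{3\varepsilon}$. Suppose that, with probability at least $L^{-\varepsilon}$, some system of cost at most $E$ carries $n$ paths of diameter at least $D$, where $E>0$.

Then there is a deterministic rectangle with sides $a$ and $(1+\eta)a$, parallel to the axes or to the diagonals, with $DL^{-\varepsilon}\le a\le2D$, for which the following holds with probability $1-o(1)$. Every copy of the rectangle is crossed by $\lceil n/I\rceil$ paths carried by a system of cost at most $EIL^{2\varepsilon}$.

The same statement holds for systems restricted to a single set.
\end{lem}

\begin{proof}
By Lemma \ref{lem-geom}, each of the paths has a subpath crossing a rectangle from a deterministic list of size at most $I$. Hence, for one rectangle on the list, $\lceil n/I\rceil$ of them do so with probability at least $p=L^{-\varepsilon}/I$. Let $\kappa$ be the minimum cost of a system carrying that many crossings of this rectangle. It is a minimum of affine functions of $K$, so it is concave in $K$.

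The vector $K$ is obtained from $J$ by reversing the signs on an even subgraph. It is almost surely the only vector of this form in the convex cone $\{K(Z)\ge0\text{ for all cycles }Z\}$. Its law is therefore the standard Gaussian law conditioned on that cone. By Pr\'ekopa's theorem \cite{Prekopa}, which states that marginals of log-concave functions are log-concave, $S(t)=\P(\kappa\ge t)$ is log-concave.

We have $S(0)\ge1-L^{-10}$ and $S(2E)\le1-p$. Thus, for $A\ge1$,
\[
S(2AE)\le S(0)^{1-A}S(2E)^A\le e^{-Ap/2}.
\]
Take $A=\ell/p$. The law of $K$ is invariant under the symmetries of the torus, and a union bound over the copies finishes the proof.
\end{proof}

\subsection{An upper bound on the number of paths}

\begin{prop}\label{prop-few}
For large $L$ and every $n\ge L^{0.66}$, the probability that some system of cost at most $nL^{0.005}$ carries $n$ paths of diameter at least $L$ is less than $L^{-\varepsilon}$.
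\end{prop}

\begin{proof}
Suppose otherwise. Apply Lemma \ref{lem-spread} to a rectangle and to its rotation about a lattice point near its centre. After renaming, we obtain a number $n\ge L^{0.659}$ and the following event of probability $1-o(1)$. There are sets $N_1,\dots,N_4$, of total cost $\lesssim E:=nL^{0.006}$, whose union $H$ contains two families of $n$ edge-disjoint paths, and every path of one family meets every path of the other. Necessarily $n\lesssim L$.

Put $X_0=M$ and $X_i=M\sd N_i$. Then $H$ is the set of edges on which these five sets do not all agree. Let $S$ consist of the vertices of the sets $\partial N_i$ and the endpoints of the $2n$ paths. On $\Omega_0$ we have $\ell|S|\lesssim E$.

Call a vertex set $A$ \emph{tight} if $A\cap S=\emptyset$, if $|A\cap T|$ is odd, and if each $X_i$ has exactly one edge in $\delta A$. In this case we also call the cut $\delta A$ tight. A \emph{balanced cycle} is a simple cycle $Z\subset H$ with a labelling $g:Z\to\{\pm1\}$, extended by zero, such that $g(\delta A)=0$ for all tight $A$.

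\begin{claim}
There are $cn^2$ pairs of balanced cycles such that different pairs are vertex-disjoint, the two cycles in a pair share an edge, and neither contains the other.
\end{claim}

Choose a maximal laminar family $\mathcal F$ of tight sets. On $\bigcup_iX_i$, the indicators of its cuts span those of all tight cuts. This is the standard uncrossing argument for odd cuts (see \cite{ELP}): for two overlapping tight sets, either their intersection and union or their two differences are tight, and the sum of the two cut indicators is preserved. It therefore suffices to check balance on $\mathcal F$.

Partition the vertices into \emph{blocks}: the maximal members of $\mathcal F$ and the remaining single vertices. Let $\Gamma$ be the graph on the blocks formed by the edges of $H$. Suppose that $e\ne e'$ are edges of $H$ leaving a tight block. Choose $i,j$ with $e\in X_i$ and $e'\in X_j$. Then $X_i\sd X_j$ has even degrees in the block and leaves it only through $e$ and $e'$. It thus contains a path joining $e$ to $e'$ through the block.

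It follows that $\Gamma$ is a minor of the torus. Also, at most five edges of $H$ leave any block, and the paths of our families have no endpoint in a tight block. So each block meets at most five paths of each family. The $n^2$ unions of one path from each family are connected and pairwise intersecting in $\Gamma$, and a set meeting all of them has at least $n/5$ blocks. By \cite{ST}, the treewidth of $\Gamma$ is at least $n/5-1$.

A graph excluding a fixed minor has a grid minor whose side is at least a constant times its treewidth \cite{DH}. Hence $\Gamma$ contains $cn^2$ disjoint subdivided ladders with five rungs. Assign to each rung the parity of its length plus the distances of its ends along the two rails. Three rungs have the same parity, and they bound two even cycles sharing a rung.

Label each even cycle alternately by $\pm1$. Through a tight block, continue it along the path in $X_i\sd X_j$ found above, labelled by $\pm(1_{X_i}-1_{X_j})$. The cut of any member of $\mathcal F$ inside this block meets the resulting cycle either not at all or in two edges with opposite labels. The claim follows.

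\smallskip
Define
\[
r_e=s_e+\sum_{B:\ e\in\delta B,\ \delta B\text{ not tight}}y_B .
\]
For a balanced cycle, \eqref{eq-dual} gives $|\langle g,w\rangle|\le r(Z)$. Put $b_B=\sum_{i=0}^4|X_i\cap\delta B|$, which is at least $|H\cap\delta B|$. Summing \eqref{eq-excess}, we have
\[
\sum_i\bigl(w(X_i)-w(M)\bigr)=\sum_is(X_i)+\sum_By_B(b_B-5).
\]
If $\delta B$ does not split $S$, then either it is tight or $b_B\ge7$. The cuts that split $S$ have total weight at most $2|S|\osc\pi$. Therefore
\begin{equation}\label{eq-res}
r(H)\le4\sum_i\bigl(w(X_i)-w(M)\bigr)+C|S|\osc\pi\lesssim E .
\end{equation}
Tightness and balance depend only on $T$, $S$ and the $X_i$. Consequently, the bound $|\langle g,w\rangle|\le r(Z)$ and the first inequality in \eqref{eq-res} remain valid for any other generic weights, with their own minimum join and potential.

Set $u=L^{0.05}$. Call a pair \emph{long} if one of its cycles has length at least $u$, and \emph{short} otherwise. We show that either alternative for the majority of the pairs has probability $o(1)$.

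\smallskip
\emph{Long pairs.} Condition on $J$, and suppose that we have $cn^2$ disjoint balanced cycles of length at least $u$. Let $\xi_e$ be new independent standard Gaussians, and put
\[
\zeta=\sqrt E/L,\qquad w'_e=\bigl|\sqrt{1-\zeta^2}\,w_e+\zeta\xi_e\bigr|=w_e+\zeta\xi_e+\rho_e .
\]
Unconditionally, $(w',T)$ has the same law as $(w,T)$, and $\E|\rho_e|\lesssim\zeta^2$. If $M'$ is the minimum $T$-join for $w'$, it follows that
\[
0\le\E\bigl[w'(M)-w'(M')\bigr]=\E\bigl[w'(M)-w(M)\bigr]\lesssim\zeta^2L^2=E .
\]
Moreover, $w'(X_i)-w'(M)$ differs from $K(N_i)$ by at most $\sum_e|\rho_e|$ plus a conditionally Gaussian term with standard deviation $O(\zeta L)$.

Apply \eqref{eq-res} to both $w$ and $w'$ and use Markov's inequality. Outside an event of probability $o(1)$, we obtain
\[
\zeta\sum_Z|\langle g,\xi\rangle|\le\ell E ,
\]
where the sum is over our cycles. Given $J$, the variables $\langle g,\xi\rangle$ are independent centred Gaussians with variance at least $u$. Their absolute values therefore sum to at least $cn^2\sqrt u$ with probability $1-o(1)$. Together these bounds give $n^4u\lesssim\ell^2EL^2$, that is, $n^3\lesssim\ell^2L^{1.956}$. This contradicts $n^3\ge L^{1.977}$.

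\smallskip
\emph{Short pairs.} If $cn^2$ pairs are short, then by \eqref{eq-res} half of them have both values $r(Z)$ at most $r_0=CE/n^2$. For a balanced cycle,
\[
\langle g,w\rangle=\int\sum_{p\in Z:\ \pi(p)=\lambda}g(p)\,d\lambda ,
\]
where $g(p)$ is the label of the edge containing $p$. The integrand is an integer, constant between consecutive critical values of $\pi$ on $Z$. The contributions of each tight cut cancel. So, wherever the integrand is nonzero, some point of that level contributes to $r(Z)$. Thus $\langle g,w\rangle$ is an integer combination of gaps between critical values on $Z$, each gap being at most $r_0$.

Near a generic $w$, each gap is a linear form with coefficients in $\frac12\Z$. By genericity, the same relation holds between the linear forms. The two labellings in a pair are linearly independent. Hence the pair contains four vertices or edges, defining two gaps in $[0,r_0]$, and two edges $e,f$, such that the Jacobian of these gaps with respect to $(w_e,w_f)$ has absolute value at least $1/4$.

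Fix such a tuple of six objects, and fix $T$ and all weights except $w_e,w_f$. Each $\pi(x)$ is a minimum of at most four affine functions of $(w_e,w_f)$. The two gaps thus define a map with a bounded number of affine pieces, and the event just described has probability $O(r_0^2)$.

There are $O(L^2u^{10})$ possible tuples, and disjoint pairs give different tuples. Outside an event of probability $o(1)$, we get $n^2\le\ell L^2u^{10}r_0^2$, that is, $n^4\lesssim\ell L^{2.512}$. This contradicts $n^4\ge L^{2.636}$.
\end{proof}

\section{The space spanned by the ground states}\label{sec-quant}

In this section we prove Theorem \ref{thm-quant}. Put $\Lambda_j=\Lambda(100jL)$ and $\Lambda=\Lambda_{m+1}$.

\subsection{The number of available paths}
Set $\gamma=4\beta$. Let $n_*$ be the largest power of two such that, with probability at least $L^{-\varepsilon}$, some system of cost at most $n_*L^\gamma$ carries $n_*$ paths of diameter at least $L$. We have
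\begin{equation}\label{eq-nstar}
L^\beta\lesssim n_*<L^{0.66}.
\end{equation}
The upper bound is Proposition \ref{prop-few}.

For the lower bound, note that on $\Omega_0$ the set $M\sd M_x$ has cost at most $3\ell$ and joins $o$ to $x$. Apply Lemma \ref{lem-spread} for single sets, with $n=1$ and $D=L^{1-\beta}$. Every copy of a certain rectangle is then crossed by a path in a set $N$ of cost at most $L^{2\beta+6\varepsilon}$. By \eqref{eq-lower}, each subpath $P\subset N$ satisfies
\[
K(P)=K(N)-K(N\setminus P)\le\|N\|+\ell .
\]
Glue these crossings, as in Remark \ref{rem-glue}, along $cL^\beta$ disjoint parallel corridors. Each corridor contains a self-avoiding path of diameter at least $L$ made of at most $L^{\beta+2\varepsilon}$ such subpaths. The union of these paths has cost at most $L^\gamma$ per path, which proves \eqref{eq-nstar}.

From now on we work on an event of probability $1-o(1)$, contained in $\Omega_0$, on which the following three statements hold.
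\begin{enumerate}
\item[(a)] A system of cost $E$ carries at most $2n_*+2EL^{-\gamma}$ paths of diameter at least $L$.
\item[(b)] Every copy of a fixed rectangle, with $L^{1-\varepsilon}\le a\le2L$, is crossed by at least $n_*L^{-3\varepsilon}$ paths carried by a system of cost at most $n_*L^{\gamma+5\varepsilon}$.
\item[(c)] No system of cost at most $nL^{0.005}$ carries $n=\lceil L^{0.66}\rceil$ paths of diameter at least $L$.
\end{enumerate}
Statement (a) follows from the maximality of $n_*$ by a union bound over powers of two. Statement (b) is Lemma \ref{lem-spread}, and (c) is Proposition \ref{prop-few}.

Suppose that $N$ contains at most $k$ edge-disjoint paths from $\Lambda_j$ to the boundary of $\Lambda_{j+1}$. By Menger's theorem, there is a vertex set between these two boxes that is left by at most $k$ edges of $N$. Keeping the edges of $N$ inside this set gives a \emph{truncation} $N^\circ$ at level $j$. It agrees with $N$ in $\Lambda_j$ and lies in $\Lambda_{j+1}$, and it has at most $k$ new odd vertices. Applying \eqref{eq-lower} to $N\setminus N^\circ$, we get
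\begin{equation}\label{eq-trunc}
\|N^\circ\|\lesssim\|N\|+\ell k .
\end{equation}

\subsection{Comparison with an arbitrary ground state}
Let $\alpha$ be any ground state. Its restriction to $\Lambda$, also denoted by $\alpha$, is the minimum join with its own boundary in the graph $\Lambda$. Let $\pi^\alpha,y^\alpha,s^\alpha$ be the objects of Section \ref{sec-pot} for this problem, rooted at a corner of $\Lambda$.

Say that $B$ \emph{splits} $\Lambda_j$ if $B$ meets the boundary of $\Lambda$, and both $\widehat B$ and its complement meet $\Lambda_j$. Let $t_j$ be the total $y^\alpha$-weight of these sets.

\begin{lem}\label{lem-alpha}
If $j\le m$, $N\subset\Lambda$ and $\partial N\subset\Lambda_j$, then
\[
K^\alpha(N)\ge\sum_By^\alpha_B\bigl(|(\alpha\sd N)\cap\delta B|-1\bigr)_+-2\ell|\partial N|-t_j .
\]
\end{lem}

\begin{proof}
Let $x$ be an interior vertex of $\Lambda$, and let $\alpha_x$ be the join attaining $\pi^\alpha(x)$. The only odd vertex of $\alpha_x\sd M$ in the interior of $\Lambda$ is $x$. So this set contains a path $P$ from $x$ to the boundary. Exchanging the initial segment of $P$ that ends at $z$ gives
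\[
\pi^\alpha(z)\le\pi^\alpha(x)-K(P[x,z])\le\pi^\alpha(x)+\ell .
\]
Thus $\pi^\alpha\le\pi^\alpha(x)+2\ell$ along all of $P$. The sets $B\ni x$ that miss the boundary therefore have total weight at most $2\ell$.

Now use \eqref{eq-excess} for $\alpha$. Suppose that $B$ gives a negative term. Then $\alpha\sd N$ misses $\delta B$, and hence $\delta\widehat B$, while $\alpha$ has exactly one edge in each of these cuts. So both $B$ and $\widehat B$ contain an odd number of points of $\partial N$. Such sets that miss the boundary have total weight at most $2\ell|\partial N|$, and the others split $\Lambda_j$.
\end{proof}

Let $k_j$ be the maximum number of edge-disjoint paths in $\alpha\sd M$ from $\Lambda_j$ to the boundary of $\Lambda_{j+1}$.

\begin{lem}\label{lem-boot}
Uniformly in $\alpha$, for $j\le5$ we have $k_j\lesssim n_*+L^{5\beta}$ and $t_j\lesssim L^{5\beta}$.
\end{lem}

\begin{proof}
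Let $W_j$ be a truncation of $\alpha\sd M$ at level $j$. Then $|\partial W_j|\le k_j$ and $K(W_j)=-K^\alpha(W_j)$. Lemma \ref{lem-alpha} gives
\begin{equation}\label{eq-W}
\|W_j\|\le3\ell k_j+t_{j+1}.
\end{equation}
Since $W_{j+1}$ carries the paths counted by $k_j$, statement (a) implies
\begin{equation}\label{eq-k}
k_j\lesssim n_*+L^{-\gamma}(\ell k_{j+1}+t_{j+2}).
\end{equation}

To bound $t_j$, take at most $L^{3\varepsilon}$ copies of the rectangle in (b), inside $\Lambda_{j+1}\setminus\Lambda_j$, such that any choice of crossings contains a circuit surrounding $\Lambda_j$ (Remark \ref{rem-glue}). If $B$ splits $\Lambda_j$, then $\widehat B$ and its complement are both connected, and both join $\Lambda_j$ to the boundary of $\Lambda$. Every such circuit therefore has an edge in $\delta B$. Hence, for one of the rectangles, every crossing has an edge in $\delta B$. One of the sets $N$ of the corresponding system then has at least $n_*L^{-3\varepsilon}/2$ edges in $\delta B$ within $\Lambda_{j+1}$.

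Truncate each of these sets $N$ at level $j+1$. By (a) and \eqref{eq-trunc}, we have $\|N^\circ\|\lesssim n_*L^{\gamma+5\varepsilon}$. Put $W=W_{j+2}$. Since $\alpha\sd W=M$ in $\Lambda_{j+2}$,
\[
K^\alpha(W)=-K(W)\le\ell k_{j+2},\qquad K^\alpha(W\sd N^\circ)=K^\alpha(W)+K(N^\circ).
\]
Apply Lemma \ref{lem-alpha} to $W$ and to $W\sd N^\circ$ and add the results. Each edge of $N^\circ$ belongs to $\alpha\sd W$ or to $\alpha\sd W\sd N^\circ$, so
\[
\sum_By^\alpha_B\bigl(|N^\circ\cap\delta B|-2\bigr)_+\lesssim n_*L^{\gamma+5\varepsilon}+\ell k_{j+2}+t_{j+3}.
\]
Sum over the sets $N$, and recall that $n_*L^{-3\varepsilon}\to\infty$. We obtain
\begin{equation}\label{eq-t}
t_j\lesssim L^{\gamma+11\varepsilon}+L^{6\varepsilon}n_*^{-1}(\ell k_{j+2}+t_{j+3}).
\end{equation}
Combining \eqref{eq-nstar}, \eqref{eq-k} and \eqref{eq-t} yields
\[
k_j+t_j\lesssim n_*+L^{5\beta}+L^{-\beta/2}\max_{j<i\le j+3}(k_i+t_i).
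\]
Trivially $k_i+t_i\le L^3$. After $6/\beta$ iterations we get $k_j+t_j\lesssim n_*+L^{5\beta}$ for $j\le8$. Substitution into \eqref{eq-t} gives the bound on $t_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-quant}(ii)]
Consider the system formed by the sets $W_2$ of $\alpha$ and of $\alpha'$. By \eqref{eq-W} and Lemma \ref{lem-boot}, its cost is $\lesssim\ell(n_*+L^{5\beta})$, and its union contains $\alpha\sd\alpha'$ in $\Lambda_2$. By (a), a truncation $W$ of $\alpha\sd\alpha'$ at level $1$ has $|\partial W|\lesssim L^{0.66}$. Since $K^\alpha(W)=-K^{\alpha'}(W)$, Lemma \ref{lem-alpha} applied to both states gives $|K^\alpha(W)|\lesssim\ell L^{0.66}$.
\end{proof}

\subsection{The Pfaffian kernel}
The use of linear algebra to bound the number of relevant edges goes back to representative sets; see \cite{KW}. We use Tutte's skew-symmetric matrix \cite{Tutte}, and the interpretation of its minors by paths and matchings from \cite{CG}.

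\begin{proof}[Proof of Theorem \ref{thm-quant}(i)]
Replace each edge $e$ of the torus by two \emph{nodes} $e^+,e^-$, one at each endpoint, joined by a link. Also link all pairs of nodes at the same vertex. In a perfect matching of this graph, the links $e^+e^-$ form an even subgraph of the torus, and every even subgraph arises in this way.

Work over the field $\mathbb F$ of real Hahn series in a variable $q$, with real exponents. The valuation $v$ is the least exponent. Give the links algebraically independent real coefficients, and multiply the coefficient of $e^+e^-$ by $q^{K_e}$. Let $A$ be the resulting skew-symmetric matrix and let $G=A^{-1}$. There is no cancellation between matchings in $\Pf A$, so $v(\Pf A)=0$. Deleting two nodes changes the parity at their vertices. Hence \eqref{eq-lower} gives $v(G_{ab})\ge-\ell$.

Define $A_\alpha$ in the same way on the graph $\Lambda$, with an additional node at each odd vertex of $(\alpha\sd M)\cap\Lambda$. These vertices lie on the boundary of $\Lambda$. The matchings of least valuation now correspond to $(\alpha\sd M)\cap\Lambda$. By Lemmas \ref{lem-alpha} and \ref{lem-boot}, the entries of $G_\alpha=A_\alpha^{-1}$ between nodes of $\Lambda_3$ have valuation at least $-t$, where $t=L^{0.001}$.

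The quantity $-A_{e^+e^-}(G_\alpha)_{e^+e^-}$ is the fraction of $\Pf A_\alpha$ contributed by matchings that use $e^+e^-$. It has nonnegative valuation and constant term $1_{\alpha\sd M}(e)$. The corresponding quantity for $G$ has constant term zero.

Let $\Delta$ be the restriction of $G_\alpha-G$ to the nodes of $\Lambda_2$, extended by zero. The matrices $A$ and $A_\alpha$ agree in the interior of $\Lambda$. Therefore $X=A\Delta A$ is supported on $\mathcal B\times\mathcal B$, where $\mathcal B$ is the set of nodes within distance one of the boundary of $\Lambda_2$. Its entries have valuation at least $-t-2\ell$. If $\mathcal I$ is the set of nodes of $\Lambda_1$, then
\begin{equation}\label{eq-factor}
\Delta_{\mathcal I\mathcal I}=G_{\mathcal I\mathcal B}\,X\,G_{\mathcal B\mathcal I}.
\end{equation}
Write the Smith normal form as $G_{\mathcal I\mathcal B}=\sum_iq^{a_i}\phi_i\psi_i^{\mathsf T}$, where $a_1\le a_2\le\cdots$ and the entries of $\phi_i,\psi_i$ have nonnegative valuation. This decomposition does not depend on $\alpha$.

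\begin{claim}
For $n=\lceil L^{0.66}\rceil$, we have $a_n>t+4\ell$, with $a_n=\infty$ if the rank is less than $n$.
\end{claim}

Otherwise some $n\times n$ minor of $G_{\mathcal I\mathcal B}$ has valuation at most $n(t+4\ell)$. By Jacobi's identity, so does the complementary minor of $A$. A term in its expansion consists of $n$ disjoint paths between $\mathcal I$ and $\mathcal B$, together with disjoint cycles covering the other nodes. Terms containing an odd cycle cancel by skew-symmetry.

Take a remaining term of least valuation. Colour its paths and cycles alternately with two colours, giving doubled links both colours. Each colour class is a matching that misses at most $2n$ nodes. The two classes give edge sets $N_1,N_2$ with
\[
|\partial N_i|\le2n,\qquad K(N_1)+K(N_2)\le n(t+4\ell).
\]
This system carries $n$ paths of diameter at least $L$, contrary to (c). The claim is proved.

\smallskip
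Insert the Smith form in both factors of \eqref{eq-factor}, and multiply the entry $(e^+,e^-)$ by $A_{e^+e^-}$. Since $a_1\ge-\ell$, every term with an index at least $n$ has positive valuation. So, in $\Lambda_1$, the vector $1_{\alpha\sd M}$ is the constant term of a vector with entries of nonnegative valuation in
\[
\operatorname{span}_{\mathbb F}\bigl\{e\mapsto A_{e^+e^-}\,\phi_i(e^+)\phi_j(e^-):\ i,j<n\bigr\}.
\]
Vectors whose constant terms are independent over $\R$ are independent over $\mathbb F$. The vectors $1_{\alpha\sd M}$ therefore span dimension at most $n^2$ in $\Lambda_1$. Finally, $1_\alpha$ is an affine function of $1_{\alpha\sd M}$.
\end{proof}

\section{Rigidity of domain walls}\label{sec-main}

\subsection{A common dual solution}
Choose the root uniformly on the torus and let its side tend to infinity. Take a subsequential weak limit of $(J,M,(y_B)_{B\text{ finite}})$, retaining the notation. The limit is translation invariant, and $M$ is a ground state. The family $\mathcal L=\{B:y_B>0\}$ is laminar, and $|M\cap\delta B|=1$ for its members. Define $s\ge0$ by the first equation in \eqref{eq-dual}.

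We still have $s|_M=0$. Indeed, on the torus, cuts with more than $k$ edges have total weight at most $k^{-1}\sum_ew_e$. Each has one edge in $M$, so their expected contribution to a given edge of $M$ is $O(1/k)$. If $|\delta B|\le k$, then $B$ or its complement has $O(k^2)$ vertices. In the latter case the edge of $M\cap\delta B$ is within distance $O(k^2)$ of the root. In the former case $B$ has bounded diameter and is retained in the limit.

Thus \eqref{eq-excess} holds for finite $N$. By \eqref{eq-sep}, Proposition \ref{prop-osc} and Fatou's lemma,
\begin{equation}\label{eq-R}
R_n:=\max_{x,x'\in\Lambda(n)}\ \sum_{B\text{ separating }x\text{ and }x'}y_B
\qquad\text{satisfies}\qquad\E R_n^2\le C\log^2(n+2).
\end{equation}

\begin{prop}\label{prop-slack}
Almost surely, a $T$-join $\alpha$ is a ground state if and only if $s|_\alpha=0$ and $|\alpha\cap\delta B|=1$ for every $B\in\mathcal L$.
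\end{prop}

\begin{proof}
These conditions imply $K^\alpha(Z)\ge0$ for finite cycles, by the computation giving \eqref{eq-excess}.

Suppose that the converse fails with positive probability. Then there is $c>0$ and either an edge $e$ or a finite set $B$ with the following property. With positive probability, $s_e>c$ and some ground state contains $e$; or $y_B>c$ and some ground state has at least three edges in $\delta B$. By the ergodic theorem, with positive probability a positive density of translates of $e$, or of $B$, has the same property.

To each of these translates in $\Lambda(L)$ associate the affine functional $1_\alpha(e)$, or $|\alpha\cap\delta B|-1$. Each functional is nonzero at some ground state. By Theorem \ref{thm-quant}(i), $O(L^{1.32})$ ground states suffice to make every functional nonzero at one of them: take a basis for the vectors of their values.

For a single ground state $\alpha$, take the set $W$ of Theorem \ref{thm-quant}(ii) for $M$ and $\alpha$. The negative terms in \eqref{eq-excess} for $W$ total at most $R_{200L}|\partial W|$. Hence only $O(L^{0.67}(1+R_{200L}))$ functionals are nonzero at $\alpha$. With probability tending to one, the total number of functionals is therefore $O(L^{1.99}\log^2L)=o(L^2)$, a contradiction.
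\end{proof}

\subsection{Finitely many walls through an edge}
A \emph{wall} is a bi-infinite self-avoiding path $P$, with the signed weights $K^\alpha|_P$, such that $\alpha$ and $\alpha\sd P$ are both ground states. This notion depends only on $J$. By Proposition \ref{prop-slack}, every bi-infinite path in the difference of two ground states is a wall. A wall meets the cut of each $B\in\mathcal L$ either not at all or in two edges with opposite signs.

Let $U$ be the set of edges on which the ground states do not all agree. Every edge of $U$ lies on a wall with $\alpha=M$, and $s|_U=0$.

\begin{lem}\label{lem-finite}
Almost surely, each edge lies on at most twelve walls.
\end{lem}

\begin{proof}
Put $d(B)=|U\cap\delta B|$, and discard the members of $\mathcal L$ with $d(B)=0$. For the others $d(B)\ge2$, and every edge of $U$ lies in one of their cuts.

The edge by which a ground state leaves $B$ determines the ground state inside $B$, since two possibilities would differ by a finite cycle. So the ground states have exactly $d(B)$ restrictions to the edges meeting $B$. In particular, $d$ is monotone under inclusion.

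\smallskip
\emph{Step 1: each edge of $U$ lies in finitely many cuts.} Suppose that $e\in U$ lies in the cuts of an infinite increasing chain $B_j$. Consider a wall through $e$ with $\alpha=M$. It meets the sets $B_j$ in increasing intervals starting at $e$.

If these intervals were bounded, the edge of $M\cap\delta B_j$ would eventually be constant. It would then be a distinguished edge of the infinite set $\bigcup_jB_j$. This is impossible by mass transport, since such unions are equal or disjoint. The intervals therefore exhaust a ray of the wall.

By laminarity, an edge on that ray, being inside some $B_j$, lies in finitely many cuts. So each such wall contains at most two exceptional edges $e$. By Theorem \ref{thm-quant}(i), the set $U\cap\Lambda(L)$ is covered by $O(L^{1.32})$ such walls with probability tending to one. The exceptional edges thus have density zero, and by stationarity there are none.

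\smallskip
\emph{Step 2: a counting inequality.} Let $B_1,\dots,B_k$ be disjoint members. Let $\mathcal E\subset U$ be such that every member whose cut meets $\mathcal E$ is contained in some $B_i$. Suppose also that no edge of $\mathcal E$ lies inside a $B_i$. Then $|\mathcal E|\le k$.

Otherwise there is a nonzero rational vector $g$ on $\mathcal E$ with $g(\delta B_i)=0$ for all $i$. Extend it inside $B_i$ by $\sum_{e\in\mathcal E\cap\delta B_i}g_e1_{\alpha_e}$, where $\alpha_e$ is a ground state leaving $B_i$ by $e$. The extension is finitely supported in $U$ and sums to zero on every cut. Then \eqref{eq-dual} gives $\langle g,w\rangle=0$, contrary to genericity.

\smallskip
\emph{Step 3: maximal members.} Consider the edges of $U$ in the cuts of maximal members. By Step 1, neither endpoint of such an edge lies in the union of an infinite chain. Step 2, applied in large boxes, shows that the intensity of these edges is at most that of the maximal members. On the other hand, each maximal member has at least two such edges, and each edge belongs to at most two such cuts.

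Equality must hold throughout. Thus $d(B)=2$ for every maximal member, and both edges of $U\cap\delta B$ lead to other maximal members. A wall entering a maximal member is therefore determined up to reversal of its signs.

\smallskip
\emph{Step 4: infinite chains.} Let $B_1,\dots,B_k$ be the maximal members strictly contained in a member $B$. Apply Step 2 to the edges of $U$ inside $B$ but not inside any $B_i$. This gives $\sum_id(B_i)\le2k+d(B)$. Together with $2\le d(B_i)\le d(B)$, it implies
\begin{equation}\label{eq-four}
\sum_i(d(B_i)-4)_+\le(d(B)-4)_+ .
\end{equation}
For $r\ge1$, consider the members that are maximal among those with at most $r$ vertices. Let $a_r$ be the intensity of the sum of $(d(B)-4)_+$ over them. By \eqref{eq-four}, $a_r$ is nondecreasing.

By Step 3, only non-maximal members contribute to $a_r$. By Step 1, for large $r$ a given edge of $U$ lies in the cut of no such contributing member. Dominated convergence gives $a_r\to0$. Hence $a_r=0$ for every $r$, and $d(B)\le4$ for every member.

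The ground states thus have at most four restrictions to the union of an infinite chain. By Step 1, a wall entering this union stays in it. It is determined by an ordered pair of distinct restrictions, which leaves at most twelve possibilities.
\end{proof}

\subsection{Conclusion of the proof}
We show that the weight of an edge on a wall is determined by the other weights on that wall. The argument is in the spirit of the rigidity phenomenon of Ghosh and Peres \cite{GP}, and uses Kolmogorov's criterion as in \cite{BDQ}.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Consider the oriented walls whose zeroth edge is one of the two edges from the origin in a positive coordinate direction. Let $\nu$ be the expected counting measure of their sequences of signed weights $(\kappa_j)_{j\in\Z}$. It is finite by Lemma \ref{lem-finite}, and shift invariant by mass transport. It suffices to treat the case $\nu\ne0$.

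Expand $\kappa_1+\dots+\kappa_n$ using \eqref{eq-dual}. The contribution of a cut cancels unless the cut separates the endpoints of the segment. By \eqref{eq-R},
\[
\int(\kappa_1+\dots+\kappa_n)^2\,d\nu\le C\log^2(n+2).
\]
Let $\mu$ be the spectral measure of the sequence, and let $f$ be the density of its absolutely continuous part. Put $I_k=[2^{-k-1},2^{-k})$. Averaging the last inequality over $n\le2^{2h+2}$ gives
\[
\sum_{k=h}^{2h-1}4^k\mu(I_k)\le Ch^2\qquad(h\ge1).
\]
Two applications of the Cauchy--Schwarz inequality yield
\[
\sum_{k=h}^{2h-1}\int_{I_k}\frac{d\theta}{f(\theta)}\ge\sum_{k=h}^{2h-1}\frac1{4^{k+1}\mu(I_k)}\ge c .
\]
Hence $\int1/f=\infty$. By Kolmogorov's interpolation theorem \cite{Kolmogorov}, this implies that $\kappa_0$ belongs to the closed linear span of $(\kappa_j)_{j\ne0}$. So there is a measurable function $\Phi$ such that, almost surely, every oriented wall with every choice of zeroth edge satisfies
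\begin{equation}\label{eq-rigid}
\kappa_0=\Phi\bigl((\kappa_j)_{j\ne0}\bigr).
\end{equation}

Suppose that $\P(e\in U)>0$, and write $\sigma_e$ for the product of the two spins coupled by $J_e$. By Fubini's theorem, we can fix the other couplings so that our almost sure conclusions hold for almost every $J_e$, and so that $e\in U$ at two values $a<b$ of $J_e$. Choose a ground state $\sigma$ at $J_e=a$ with $\sigma_e=1$, and a ground state $\sigma'$ at $J_e=b$ with $\sigma'_e=-1$.

Increasing $J_e$ preserves $\sigma$, and decreasing it preserves $\sigma'$. Both are therefore ground states throughout $[a,b]$. Fix a bi-infinite path through $e$ in their difference. For almost every $J_e\in[a,b]$ it is a wall with $\kappa_0=J_e$, and its other signed weights do not depend on $J_e$. This contradicts \eqref{eq-rigid}.

Thus $U$ is almost surely empty, and the proof is complete.
\end{proof}

\appendix

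\section{Oscillation of the potential}\label{app-osc}

For a sign vector $\tau$ on the edges of the torus, say that $\tau$ has \emph{defect} $x$ if $\partial\{\tau=-1\}=\{o\}\sd\{x\}$. Let $\varphi(x)$ be the maximum of $\sum_eJ_e\tau_e$ over such vectors. Then $\varphi(x)=\sum_ew_e-2\pi(x)$.

Orient the edges. For $e=(x,y)$, let $A_e$ and $B_e$ be the maxima of $\sum_{f\ne e}J_f\tau_f$ over vectors with $\tau_e=1$ and with defect $x$ and $y$, respectively. The function $h_e=(A_e-B_e)/2$ does not depend on $J_e$. Reversing $\tau_e$ moves the defect across $e$, so
\begin{equation}\label{eq-grad}
\varphi(x)-\varphi(y)=u(J_e,h_e),\qquad u(z,h)=|h+z|-|h-z| .
\end{equation}

\begin{lem}\label{lem-det}
For generic $J$, let $Dh=(\partial h_e/\partial J_f)_{e,f}$. If $|b_e|<1$ for all $e$, then
\[
\det\bigl(1+\diag(b)Dh\bigr)\ge\prod_e(1-b_e^2)^{1/2}.
\]
\end{lem}

\begin{proof}
By genericity, the maximizers for $A_e$ and $B_e$ differ on a simple path from $x$ to $y$. Together with $e$, this path forms a cycle $Z_e$. Let $\omega_e$ denote $Z_e$ together with the common signs outside it. Then
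\[
p_e:=A_e+B_e=2\sum_{f\notin Z_e}J_f\tau_f,\qquad h_e=\sum_{f\in Z_e\setminus\{e\}}J_f\tau_f,
\]
where $\tau$ is the maximizer for $A_e$.

If $f\in Z_e$, reversing signs along arcs of $Z_e$ gives competitors for $A_f$ and $B_f$ whose values sum to $p_e$. So $p_f\ge p_e$. By genericity, equality holds only if $\omega_f=\omega_e$. Ordering the edges by $p_e$ therefore makes $Dh$ block triangular, with one diagonal block for each value of $\omega_e$.

Within a block, number and orient the edges along their common cycle. Changing an orientation only changes the sign of a row. The maximizers for different edges differ by reversing an arc, and possibly the whole cycle. Hence the block has entries $t_it_j\sgn(j-i)$ for some signs $t_i$.

The principal minors of $(\sgn(j-i))$ equal $1$ in even size and $0$ in odd size. The block thus contributes
\[
\tfrac12\Bigl(\prod_i(1+b_i')+\prod_i(1-b_i')\Bigr)\ge\prod_i(1-b_i^2)^{1/2},\qquad b_i'=\pm b_i .
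\]
Multiplying over the blocks proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-osc}]
Put
\[
V(z,h)=e^{z^2/2}\int_z^\infty u(a,h)e^{-a^2/2}\,da .
\]
This function is even in $z$ and odd in $h$, and it satisfies $zV-\partial_zV=u$. For $z,h>0$ we have $u=2\min(z,h)$. The elementary Gaussian tail bounds give
\[
|V|\le2,\qquad|\partial_zV|\le1,\qquad|\partial_hV|\le\sqrt{2\pi}.
\]

Let $\theta$ be a vector with $\|\theta\|_\infty$ sufficiently small, and define $\Psi(J)_e=J_e+\theta_eV(J_e,h_e)$. Factor $1+\theta_e\partial_zV$ out of each row of $D\Psi$. Lemma \ref{lem-det} then gives, almost everywhere,
\[
\det D\Psi\ge\exp\Bigl(\sum_e\theta_e\,\partial_zV(J_e,h_e)-C\|\theta\|_2^2\Bigr).
\]
The map $\Psi$ is Lipschitz and at bounded distance from the identity, so it has degree one. The change of variables formula for the Gaussian density yields
\[
1=\E\Bigl[\exp\Bigl(-\sum_e\theta_eJ_eV-\tfrac12\sum_e\theta_e^2V^2\Bigr)\det D\Psi\Bigr].
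\]
Therefore
\[
\E\exp\Bigl(-\sum_e\theta_eu(J_e,h_e)\Bigr)\le e^{C\|\theta\|_2^2}.
\]

Take for $\theta$ a small fixed multiple, of either sign, of the unit current flow between vertices $x$ and $x'$ at distance at most $n$. This flow has entries bounded by one and energy $O(\log(n+2))$. By \eqref{eq-grad}, we get
\[
\E e^{c|\pi(x)-\pi(x')|}\le(n+2)^C .
\]
Summing over pairs of vertices of $Q$, and bounding the variation inside an edge by $w_e$, proves the proposition.
\end{proof}

\section{Paths and rectangles}\label{app-geom}

The idea that a path with no elongated piece must be very long appears in the work of Bollob\'as and Riordan \cite{BR}.

\begin{lem}\label{lem-geom}
There is $\eta>0$ such that, for large $L$ and $L^{1/2}\le D\le L$, the following holds on the torus of Section \ref{sec-cheap}. There is a list of at most $(L/D)^2L^{3\varepsilon}$ rectangles such that every self-avoiding lattice path of diameter at least $D$ has a subpath crossing one of them. The rectangles have sides $a$ and $(1+\eta)a$, with $DL^{-\varepsilon}\le a\le2D$, parallel to the axes or to the diagonals.
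\end{lem}

\begin{proof}
Regard paths as continuous curves, and let $p=3/\varepsilon$. Choose $\lambda>0$ with $3(1-10\lambda)^p\ge1$ and an integer $k\ge\lambda^{-p}$. Then choose $0<\eta_0\le\lambda/2$ with $(1+\eta_0)^{-k-1}\ge1-\lambda$.

Call a path \emph{elongated} if its widths in the coordinates $x,y$, or in the coordinates $x+y,x-y$, have ratio at least $1+\eta_0$, the larger over the smaller.

\begin{claim}
A path of diameter $1$ with no elongated subpath of diameter at least $1/2$ contains $k$ disjoint subpaths of diameter $\lambda$, or three of diameter $1-10\lambda$. Here subpaths may share endpoints.
\end{claim}

Let $P_1$ join extreme points of the path in a coordinate of width $1$. Given $P_j$, let $P_{j+1}\subset P_j$ join its extreme points in the other coordinate. For $j\le k+1$, the endpoints of $P_j$ differ by at least $1-\lambda$ in the relevant coordinate.

If for every $j\le k$ one of the two arcs of $P_j\setminus P_{j+1}$ has diameter at least $\lambda$, we are done. Otherwise, for some $j$, the endpoints of $P_j$ differ by at least $1-3\lambda$ in both coordinates. One diagonal width of $P_j$ is then at least $2-4\lambda$, so the other is at least $2-5\lambda$. The path thus passes within $5\lambda$ of all four corners of a unit square containing it. This proves the claim.

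\smallskip
Start with a subpath of diameter $D$ and apply the claim repeatedly, down to diameters of order $DL^{-\varepsilon}$. The sum of the $p$-th powers of the diameters does not decrease. If no elongated subpath were found, we would obtain $cL^{\varepsilon p}=cL^3$ disjoint subpaths of length at least one. This is impossible, since a self-avoiding path of diameter $D$ has length $O(D^2)$.

An elongated subpath crosses a rectangle of aspect ratio $1+\eta$, where $\eta=\eta_0/4$, with a margin proportional to its size. We may therefore choose $a$ from a geometric progression and the centre from a mesh proportional to $a$. This leaves $O((L/D)^2L^{2\varepsilon}\log L)$ rectangles.
\end{proof}

\begin{rmk}\label{rem-glue}
Two perpendicular copies of such a rectangle, with centres at distance less than $\eta a/4$, have intersecting crossings. Place copies of both orientations along a curve, at spacing $\eta a/10$. Any choice of crossings then has a connected union that follows the curve within distance $O(a)$. Straight lines give the corridors used in \eqref{eq-nstar}. The middle curve of a sufficiently wide annulus gives the circuits used in Lemma \ref{lem-boot}.
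\end{rmk}

\end{document}
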